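# Non-isomorphic connected graphs are never Ramsey equivalent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two graphs are Ramsey equivalent if they have the same Ramsey graphs for edge-colourings with two colours. Fox, Grinshpun, Liebenau, Person and Szabó asked whether two non-isomorphic connected graphs can be Ramsey equivalent. We prove that they cannot.

## 1. Introduction

Graphs are finite and simple, and copies need not be induced. Write $G\to H$ if every 2-colouring of $E(G)$ contains a monochromatic $H$. Following Szabó, Zumstein and Zürcher [13], call $H$ and $H'$ *Ramsey equivalent* if $G\to H\iff G\to H'$ for every $G$. For example, if $k\ge4$ then $K_k$ is equivalent to the disjoint union of $K_k$ and $K_{k-1}$ [4]. Fox, Grinshpun, Liebenau, Person and Szabó [7] asked for an example with both graphs connected.

**Theorem 1.** *If $H$ and $H'$ are non-isomorphic connected graphs, then some graph is Ramsey for exactly one of them.*

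**Previous results.** The conclusion was known in the following cases.

- One graph is a clique [7], or a path, a star or a graph on at most five vertices [2], or an odd cycle [12]. Further families defined by colouring conditions appear in [2, 12].
- Both graphs are 3-connected (Clemens, Liebenau and Reding [6]).
- The graphs differ in clique number, odd girth or 2-density (by theorems of Nešetřil–Rödl and Rödl–Ruciński; see [12]), in chromatic number (Savery [12]), or in girth (Reiher and Rödl [9]).
- The graphs are trees of different orders. This follows from [2] and the recently proved Erdős–Sós conjecture [1, 11].

In October 2026, Axenovich and Schmitteckert [3] settled the analogue for vertex colourings and recorded the edge question as open.

**Method.** Our construction resembles the form of Nešetřil–Rödl amalgamation introduced by Gruslys [8]. He lets the parts be sparse graphs rather than independent sets, so that any edge-colouring reduces to a pattern on a fixed template, while a planned colouring survives the construction. His parts are joined completely, which is too dense here. We carry out a similar reduction using the girth Ramsey theorem (Lemma 5).

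For graphs with cycles, we use this reduction to build $G\to H$ together with a planned colouring in which every monochromatic $H$ is an entire red component and $H'$ does not occur. Section 5 constructs a weak version of the signal senders of Burr, Erdős and Lovász [5]. Sections 6 and 7 introduce one invariant that excludes $H'$ in red and another that excludes it in blue. Trees need a separate argument, which comes first.

## 2. Trees

The next lemma slightly refines the Erdős–Sós theorem. The counting argument is due to GPT-6 Astra [1] (see also [11]); we modify only its last step.

**Lemma 2.** *Let $T$ be a tree on $k\ge3$ vertices. If a $T$-free graph $G$ has $v$ vertices, $h$ of which have degree at least $k-1$, then $2e(G)\le(k-2)v-h$.*

*Proof.* A *flag* is an ordering $x_1,\dots,x_v$ of $V(G)$ together with an index $i$ such that $x_1x_i\in E(G)$. There are $2e(G)(v-1)!$ flags. A flag *contains* a rooted tree if $G[x_1,\dots,x_i]$ has a copy of it rooted at $x_1$.

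We claim that at most $(t-1)v!$ flags fail to contain a given rooted tree $U$ with $t\ge1$ edges. This is clear for $t=1$, and we use induction.

Suppose the root is a leaf. Delete it and root the remaining tree $U_0$ at its neighbour. For each ordering, discard the first flag containing $U_0$. Exchanging $x_1$ and $x_i$ maps the other flags containing $U_0$ injectively to flags containing $U$. This gives the bound.

Otherwise split $U$ at its root into smaller rooted trees $U_1,U_2$. For each ordering, discard the first flag containing $U_1$. Consider any other flag containing $U_1$ but not $U$. Write its ordering as $x_1ABC$, where $A$ ends at the discarded index and $B$ ends at $i$. The flag $x_1BAC$, with its index at the end of $B$, does not contain $U_2$. This map is injective: $A$ is the shortest initial segment of $AC$ that ends at a neighbour of $x_1$ and, together with $x_1$, contains a rooted $U_1$. So at most $\big((e(U_1)-1)+1+(e(U_2)-1)\big)v!$ flags fail to contain $U$. This proves the claim.

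Now let $U$ be $T$ minus a leaf, rooted at the neighbour of that leaf. Since $G$ is $T$-free, a copy of $U$ rooted at $x_1$ includes every neighbour of $x_1$. Thus each ordering has at most one flag containing $U$, and none if $\deg x_1\ge k-1$. Hence
$$2e(G)(v-1)!\le(k-3)v!+(v-h)(v-1)!.\qquad\square$$

**Proposition 3.** *Theorem 1 holds if one of the graphs is a tree.*

*Proof.* Suppose one graph is a star $K_{1,t}$, the smaller one if both are stars. Then $K_{1,2t-1}$ separates them, or $K_1$ if $t=0$. A regular graph of large degree and girth separates a tree from a graph with a cycle. So consider non-isomorphic trees $T,T'$, neither a star, with $4\le k=|T|\le|T'|$.

Take a $(k-1)$-regular bipartite graph $\Lambda$ of very large girth. Its line graph is the union of cliques $Q_z\cong K_{k-1}$ for $z\in V(\Lambda)$. Fix an edge $s=z_0z_1$ of $\Lambda$. Obtain $D$ from the line graph by deleting the edges of $Q_{z_0}$. We claim that $Q_{z_1}$ is monochromatic in every colouring of $D$ with no monochromatic $T$.

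For the two colour classes $D_i$, put $\Delta_i=(k-2)|D|-2e(D_i)$. These numbers sum to $(k-1)(k-2)$. By Lemma 2, at most $\Delta_i$ vertices have degree above $k-2$ in $D_i$. All degrees are at most $2k-4$, so at most $k\Delta_i$ vertices have degree different from $k-2$. Thus all but $O_k(1)$ vertices $x$ have the following property: every vertex within distance $k$ of $x$ has degree $k-2$ in both colours.

For such an $x$, its component in either colour is $K_{k-1}$. Otherwise that colour has an induced path $xyz$. Choose a path $\ell pqr$ in $T$ with $\ell$ a leaf, map $p,q,r$ to $x,y,z$, and extend greedily to $T-\ell$. Since $z$ is not adjacent to $x$ in this colour, $x$ still has an unused neighbour for $\ell$, a contradiction. It follows that only $O_k(1)$ of the cliques $Q_z$ are not monochromatic.

A $K_{k-1}$ with a pendant edge contains $T$. So all edges leaving a monochromatic $Q_z$ have the opposite colour. Consequently, if $z\ne z_0$ and $k-2$ of its neighbours have monochromatic cliques, then $Q_z$ is monochromatic. If $Q_{z_1}$ were not monochromatic, we could therefore extend $z_0z_1$ to a path, almost as long as the girth, along which no clique is monochromatic. This proves the claim.

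Attach a copy of $D$ by its vertex $s$ to each vertex of a copy of $T$, and call the result $G$. In a colouring with no monochromatic $T$, the claim forces any two adjacent edges of the central $T$ to have the same colour. Hence $G\to T$.

Finally, colour $Q_z$ blue for $z$ on the side of $z_1$, and colour all other edges red. Every monochromatic component is $K_{k-1}$ or $T$, so $G\not\to T'$. $\square$

## 3. Homogenisation

From now on $H$ and $H'$ are connected and contain cycles. Put $n=\max(|H|,|H'|)$. A graph or vertex set is *small* if it has at most $n$ vertices. A property holds *locally* if it holds for all small subgraphs. Fix a linear order $\prec$ on isomorphism types, by the number of vertices plus edges, with ties broken arbitrarily.

We distinguish the planned colouring from arbitrary ones. A *painted graph* $G$ has a fixed partition of its edges into spanning subgraphs $G_{\rm red}$ and $G_{\rm blue}$. A *colouring* is any map $E(G)\to\{0,1\}$. It is *good* if it has no monochromatic $H$.

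A *tree amalgam* is a graph presented by a tree decomposition. Its bags are regarded as induced subgraphs, and the intersection of two adjacent bags is an *adhesion*. It can be built from any one bag by attaching the others successively along adhesions. An *excursion* from a bag is a path of length at least two with only its ends in that bag. Both ends then lie in one adhesion.

We use the girth Ramsey theorem of Reiher and Rödl [9] in its ordered form [10, Theorem 3.1]. A family of hypergraphs is a *forest of copies* if it can be enumerated so that each member meets the union of its predecessors in at most one vertex, or in a hyperedge shared with a predecessor.

**Theorem 4.** *Let $F$ be an ordered linear uniform hypergraph and let $r,\ell\in\mathbb N$. There is an ordered linear hypergraph with a system $\mathcal H$ of induced ordered copies of $F$ such that:*

- *every $r$-colouring of the hyperedges makes some member of $\mathcal H$ monochromatic;*
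- *every $\mathcal N\subseteq\mathcal H$ with $2\le|\mathcal N|\le\ell$ becomes a forest of copies after adding at most $|\mathcal N|-2$ members of $\mathcal H$.*

Painted graphs may carry vertex labels and edge marks, which embeddings must preserve. Let $W$ be a painted graph with a possibly empty list of disjoint vertex sets, within each of which the labels are distinct. A *tiling* of a painted graph $P$ is a family of induced embeddings of $W$. Their images are *tiles*, and the images of the listed sets are *joints*. We require that:

- two tiles are disjoint or meet in a joint of both;
- the joints can be linearly ordered so that every embedding lists its joints in increasing order.

The second condition holds whenever each joint has the same position in all tiles containing it.

**Lemma 5 (homogenisation).** *Given a tiling of $P$, there is a painted graph $P^*$, which is a union of designated induced copies of $P$, with the following properties.*

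1. *Every colouring of $P^*$ has a copy of $P$ whose tiles are all coloured identically.*
2. *Any subgraph on at most $2n$ vertices, together with any one designated copy, lies in a tree amalgam of designated copies. Each nonempty adhesion is a tile or a joint of both adjacent copies.*

*Proof.* Let $F$ be the ordered linear hypergraph whose points are the joints and whose hyperedges are the tiles. If tiles have fewer than two joints, add two private dummy points to each hyperedge, after all joints in the order. Apply Theorem 4 with $r=2^{e(W)}$ and $\ell$ large.

Take a copy of $P$ for each member of $\mathcal H$. Identify tiles lying over the same hyperedge. Identify joints lying over the same point if they are isomorphic as labelled painted graphs. The ordering and the labels make these identifications consistent.

Two copies meet in a tile, a joint or nothing, so they are induced. Colouring each hyperedge by the colouring of its tile gives (1). A forest of copies of $F$ yields a tree amalgam of copies of $P$, which gives (2). $\square$

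When the tiles are disjoint we use no joints.

## 4. Sparse graphs and atoms

Let
$$m=\max\Big\{\frac{e(F)-1}{|F|-2}:F\subseteq H,\ |F|\ge3\Big\}>1.$$
Put $\delta(F)=m|F|-e(F)$. For a vertex set, use the induced subgraph. A graph is *sparse* if $\delta(Z)\ge2m-1$ whenever $|Z|\ge2$, and such a set is *tight* if equality holds. Thus $H$ is sparse. By submodularity, two tight sets of a sparse graph with at least two common vertices have tight union and intersection.

An *atom* is a graph $F$ with $|F|\ge3$ and $\delta(F)=2m-1$, all of whose proper subgraphs on at least three vertices have larger $\delta$. The graph $H$ contains an atom. We use three basic facts.

- An atom has minimum degree at least $\mu=\max(2,m)$, as one sees by deleting a vertex.
- An atom is 2-connected, since a separation at one vertex would give $\delta\ge2(2m-1)-m>2m-1$.
- In a sparse graph, an atom meeting a tight set in at least two vertices lies in that set or meets it in exactly an edge.

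As in Hrushovski's predimension constructions, call $A\subseteq V(G)$ *closed* if $\delta(Z)\ge\delta(Z\cap A)$ for all small $Z$. Closedness is transitive. In a locally sparse graph $G$, the empty set and single vertices are closed. So is any pair $uv$ for which $G+uv$ is locally sparse.

**Lemma 6.** *Let $G$ be the union of induced subgraphs $G',G''$ whose common vertex set $A$ is closed in $G''$. Then $V(G')$ is closed in $G$. If $G'$ and $G''$ are locally sparse, so is $G$, and every small atom lies in $G'$ or $G''$.*

*Proof.* For small $Z$,
$$\delta(Z)-\delta(Z\cap G')=\delta(Z\cap G'')-\delta(Z\cap A)\ge0.$$
This gives closedness, and sparsity when $|Z\cap G'|\ge2$. Otherwise all edges in $Z$ belong to $G''$, and sparsity is immediate.

An atom $Z$ lying in neither side has at least two vertices in $A$, by 2-connectivity. Then $Z\cap G'$ is a proper subset with at least three vertices and $\delta(Z\cap G')\le\delta(Z)$, a contradiction. $\square$

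**Lemma 7.** *Let $Q\subseteq H$ be a union of atoms and let $p\in V(Q)$. There is an edge $xy$ of $Q-p$ such that $x$ lies in at most two atoms of $Q$, and each of them contains $xy$.*

*Proof.* We have
$$\sum_{x\ne p}\big(\deg_Qx+\mathbf 1_{xp\in E(Q)}\big)=2e(Q)<2m(|Q|-1).$$
Choose $x$ whose summand is less than $2m$. Any two atoms through $x$ must share an edge at $x$, so their union is tight. A third atom cannot lie in that union, by Lemma 6, and so shares at most one edge with it. Three atoms through $x$ would therefore give $\deg_Qx\ge3\mu-2\ge2m$.

If there are two atoms, let $xy$ be their common edge. Here $\deg_Qx\ge2m-1$, so $x$ is not adjacent to $p$. If there is one atom, choose any neighbour $y\ne p$ of $x$ in it. $\square$

**Lemma 8.** *There is a partition $V(H)=V_1\cup V_2$ and a forest $N$ of crossing edges such that every atom has a crossing edge in $N$ and a crossing edge outside $N$.*

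*Proof.* We prove this for all subgraphs of $H$ by induction. If there are no atoms, it is trivial. Otherwise take $xy$ from Lemma 7, applied to the union of the atoms, and apply induction after deleting $x$. We shall place $x$ and add at most one edge at $x$ to $N$.

An atom $F\ni x$ *needs $N$* if $F-x$ has no edge of $N$. It *needs $\overline N$* if $F-x$ has no crossing edge outside $N$. If it needs both, the connected graph $F-x$ lies on the side of $y$.

If no atom needs $N$, put $x$ opposite $y$. Otherwise, putting $x$ opposite $y$ and adding $xy$ to $N$ works unless some atom $F_1$ needs $\overline N$ and contains a neighbour $z_1$ of $x$ opposite $y$.

In that case $F_1$ does not need $N$, so the other atom $F_2$ does. Choose a neighbour $z_2\ne y$ of $x$ in $F_2$. Put $x$ opposite $z_2$ and add $xz_2$ to $N$. One of $xy,xz_1$ is then a crossing edge of $F_1$ outside $N$. If $F_2$ also needs $\overline N$, then $z_2$ is on the side of $y$, and $xy$ serves. $\square$

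A graph is *atomic* if it is a 2-connected union of atoms. The maximal atomic subgraphs of $H$ are the blocks of the union of its atoms; call them *atom-blocks*. Let $K$ be the $\prec$-largest atom-block. Every copy of $K$ in $H$ is an atom-block. A graph is *low* if it is sparse and all its atomic subgraphs are $\prec K$. Low graphs are $K$-free.

An edge $xy$ of an atom-block $Q$ is *loose* if, for one of its ends $x$, every atom of $Q$ through $x$ contains $xy$. A *loose matching* is a matching of loose edges, at most one from each atom-block.

Root each component of the union of the atoms at a vertex. Working outwards through the blocks, fix:

- a loose matching $M_0$ with an edge in every atom-block, using Lemma 7 to avoid the vertex nearest the root;
- a set $J$ containing exactly one vertex of every atom-block.

The graph $H-M_0$, obtained by deleting the edges of $M_0$, is low.

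A *connector* is a graph $C$ with specified disjoint vertex pairs, called *ports*, that satisfies two conditions. First, $C$ with all ports added as edges is locally sparse. Second, no small cycle made of ports and edges of small atoms of $C$ contains a port.

If $M$ is a loose matching, then $H-M$ is a connector with ports $M$. Indeed, a forbidden cycle would lie in one atom-block. It would leave the end $x$ of that block's loose edge along an atom of $H-M$, and the block has no such atom through $x$.

**Lemma 9.** *Consider a tree amalgam of connectors and pairwise disjoint, locally sparse graphs called hosts. Suppose every nonempty adhesion is between a connector and a host, is a port of the connector, and is closed in the host. Then the amalgam is locally sparse, and every small atomic subgraph lies in one bag.*

*Proof.* Adhesions are closed on both sides. By Lemma 6, the amalgam is locally sparse and each small atom lies in a bag.

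Take a cycle of a small atomic subgraph that uses a non-port edge of a connector. Replace its excursions from that connector by ports. The definition of a connector shows that there were no excursions. Any two edges of a 2-connected graph lie on a common cycle, so the atomic subgraph lies in that connector. If it uses no such edge, it lies in a host. $\square$

## 5. A weak signal sender

A *frame* is a graph with a specified matching of edges, also called ports, satisfying the following condition.

> Let $f$ be empty, a vertex or an edge. The vertices can be ordered, starting with those of $f$, so that for every port $ab\ne f$ with $a$ before $b$, the only earlier neighbour of $b$ is $a$.

Induced subgraphs of frames are frames. No port lies in a triangle, as one sees by taking $f$ to be another edge of the triangle.

**Proposition 10.** *There is a painted graph $\Gamma$ with a matching of red edges, called terminals and divided into two nonempty classes, such that:*

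1. *every good colouring that is constant on each class gives both classes the same colour;*
2. *$\Gamma_{\rm red}$ and $\Gamma_{\rm blue}$ are locally low, and are connectors with the terminals as ports;*
3. *every small induced subgraph of $\Gamma_{\rm red}$ is a frame, with its terminals as ports.*

*Proof.* Let $G_1$ consist of two disjoint copies of $H$, with $M_0$ red and all other edges blue. The two copies of $M_0$ are its two classes of terminals. Its *cells* are the terminals and the remaining single vertices. Give its vertices distinct labels.

Every graph $G$ in this proof is partitioned into labelled copies of these cells. A terminal inherits its class from its labels. Edges between different cells are *links*. For a paint $c$, let $G^c$ be $G_c$ together with all terminals.

**Firm sets.** A union $A$ of cells is *firm* if it is closed in both $G^{\rm red}$ and $G^{\rm blue}$, and the following holds. In every family of at most $n$ cells, not all in $A$, some cell outside $A$ has at most one vertex with red links to other members.

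Firmness is transitive. The first assertion of Lemma 6 also holds for firmness: find the required cell in the part of the family lying in $G''$. Thus, in a tree amalgam whose adhesions are firm on both sides, a set firm in one bag is firm in the amalgam. Lemmas 5 and 6 now give:

$(*)$ *Suppose both graphs $P^c$ are locally sparse, and the empty set, tiles and joints are firm in $P$. Then homogenisation preserves this local sparsity and all firm sets of the designated copies. Every small red or blue atom lies in a designated copy.*

A *skeleton* is a painted, labelled spanning subgraph of $H$ in which each vertex is placed in its own cell, receiving a pendant terminal if its label requires one. In a skeleton both graphs $G^c$ are sparse. The empty set, each cell, and the union of the cells of any two vertices adjacent in $H$ are firm. This follows because edges of $H$ are closed, pendant vertices increase $\delta$, and each cell has only one vertex incident with links.

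**Invariants.** We construct graphs $G_k$ for $k\ge2$, each with a set $D_k$ of links and a set of *marked* edges, satisfying the following.

**(A)** Both $G_k^c$ are locally sparse. The empty set and all cells are firm. If a link is red or belongs to $D_k$, its two cells form a firm set and span no other link.

**(B)** All terminals and all edges of small red or blue atoms are marked. Every small 2-connected marked subgraph contains no terminal and is $\prec K$.

**(C)** Every small marked path between the two cells of a link in $D_k$ has length at least $2^{k-2}$.

Gluing two graphs along a single cell preserves the second sentence of (B). A marked cycle crossing that cell would give a marked cycle through its terminal on one side. Such gluing also does not shorten marked distances within either side, since an excursion can be replaced by the terminal.

An unordered pair of labels $ab$ is *admissible* if $a=b$ or if $a,b$ lie in different cells of $G_1$. All links will have admissible label pairs. A *rule* assigns a bijection $\varphi_{ab}:\{\text{red},\text{blue}\}\to\{0,1\}$ to each admissible pair. A link with labels $ab$ and paint $c$ *follows* the rule if its colour is $\varphi_{ab}(c)$. The last invariant is:

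**(D)** If $D_k$ follows a rule in a good colouring, then some copy of $G_1$ has all its blue edges of one colour.

**Step 1: constructing $G_2$.** For each link $e=ab$ of $G_1$, take a red $H-M_0$. Identify every pair of $M_0$ with $e$ in a new copy of $G_1$. Give each remaining vertex the label $a$ and its own cell. Let $P$ be the disjoint union of these graphs, tiled by the copies of $G_1$, and homogenise.

For every ordered admissible pair $a\ne b$ and every paint $c$, also add a disjoint skeleton on all of $H$. Label $J$ by $b$ and the other vertices of $H$ by $a$. Paint the edges avoiding $J$ red, those with one end in $J$ blue, and those inside $J$ with $c$.

Call the result $G_2$, and let $D_2$ consist of all links outside the tiles. Mark the terminals and the edges of small red or blue atoms.

The graph $P^{\rm blue}$ is a disjoint union of copies of $H$ and cells. Each tile is a union of its components, and each red link joins different components. The graph $P^{\rm red}$ is a disjoint union of skeletons and cells. Hence $P$ satisfies (A) and its tiles are firm. By $(*)$, $G_2$ satisfies (A).

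For (B), the connector property of $H-M_0$ shows that no marked cycle of $G_1$ contains a terminal. The excursion argument of Lemma 9 shows that a small marked cycle using an edge of a red $H-M_0$ stays in that copy. In an added skeleton, a red or blue atom avoids $J$. Thus every small 2-connected marked subgraph is terminal-free and is a proper subgraph of an atom-block. Condition (C) is trivial.

For (D), suppose $D_2$ follows $\varphi$. If $\varphi_{ab}\ne\varphi_{aa}$, then $\varphi_{ab}(\text{blue})=\varphi_{aa}(\text{red})$, and an added skeleton contains a monochromatic $H$. So $\varphi_{aa}=\varphi_{ab}=\varphi_{bb}$ for all admissible pairs, and all the bijections coincide. All red links therefore have one colour, say 1. In a copy of $P$ with identically coloured tiles, every link $e$ of a tile must then have colour 0.

**Step 2: from $G_k$ to $G_{k+1}$.** Use the partition and forest of Lemma 8. A *template* with parameters $(a,b,c,c_1,c_2)$ is the following skeleton on $H$.

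- Label $V_1$ by $a$ and $V_2$ by $b$.
- Paint $N$ with $c$, and the other crossing edges with the opposite paint.
- Paint the edges inside $V_i$ with $c_i$.

By Lemma 8, a template has no red or blue atom.

For each $e\in D_k$, order its ends, and let $a,b$ be their labels and $c$ its paint. For each choice of $c_1,c_2$, take the corresponding template. Attach a new copy of $G_k$ to every edge of $N$, identifying that edge and its cells with $e$ and its cells, with the first end of $e$ in $V_1$.

Let $P$ be the disjoint union of these graphs. Its tiles are the copies of $G_k$, and its joints are their cells. Put $G_{k+1}=P^*$. Let $D_{k+1}$ consist of all links outside the tiles, and leave these links unmarked.

The attachment sets are firm on both sides. So (A) and the first sentence of (B) follow from Lemma 6 and $(*)$.

The incidence graph between tiles and cells is a forest, both in $P$ and in the tree amalgams of Lemma 5. All marked links lie in tiles. The observation about gluing along a cell gives the rest of (B).

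The ends of a link in $D_{k+1}$ are not adjacent in $N$. A marked path between their cells must therefore cross at least two tiles, each from one cell of $e$ to the other. This gives (C).

For (D), suppose $D_{k+1}$ follows $\varphi$, and take a copy of $P$ with identically coloured tiles. If some $e\in D_k$ does not follow $\varphi$, all crossing edges in its templates have one colour. A suitable choice of $c_1,c_2$ then gives a monochromatic $H$. So $D_k$ follows $\varphi$ in these tiles, and induction applies.

**Step 3: obtaining a rule.** Choose $k$ with $2^{k-2}\ge n$. Add to $G_k$ disjoint copies of all templates with admissible labels. Let $D$ consist of $D_k$ and their links. Conditions (A) and (B) hold, and no small marked path joins the two cells of a link in $D$.

The *type* of a link is its label pair and paint. For each type in turn, homogenise, taking as tiles the pairs of cells joined by $D$-links of that type. The joints are those cells, and $D$ is inherited from the designated copies. If the two labels differ, each joint has a fixed position. If they agree, the tile has an automorphism exchanging its cells, so any order of the joints works.

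By $(*)$, each homogenisation preserves (A) and the first sentence of (B). When we glue along a tile, neither side has a small marked path between its cells, so the union has none. A small connected marked graph therefore meets at most one of those cells. The observation about gluing along a cell now preserves the rest of (B), and the absence of small marked paths between the cells of $D$-links. Let $\Gamma$ be the final graph.

Every good colouring of $\Gamma$ has a copy of the initial graph of this step in which the colour of a $D$-link depends only on its type. The templates with $a=b$ show that the two paints receive different colours on each pair $aa$. The other templates then show the same for each admissible $ab$. Thus $D$ follows a rule. By (D), some $G_1$ has all its blue edges of one colour. If each terminal class is constant, both must have the other colour. This proves (1).

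Statement (2) follows from (A) and (B).

For (3), the cells meeting $f$ form a firm set. By repeatedly removing a cell supplied by firmness, order the cells meeting the given small subgraph so that those meeting $f$ come first, and each later cell has at most one vertex with red links to earlier cells. List $f$, then the rest of its cells, then each later cell with that vertex first. The cells meeting $f$ span no link other than possibly $f$, so this ordering is as required. $\square$

## 6. Decompositions and forcing

Let $\mathcal Q$ be a class of graphs closed under subgraphs. A *$\mathcal Q$-decomposition* of a graph $Z$ is a tree amalgam $T\supseteq Z$ on $V(Z)$ such that:

- every adhesion is empty, a vertex or an edge;
- every bag is designated either as a frame or as a *piece* belonging to $\mathcal Q$;
- every edge is *owned* by at most one bag, where a piece owns all its edges and a frame owns its non-port edges;
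- every copy of $K$ in $Z$ lies in a piece.

Let $\mathcal T(\mathcal Q)$ be the class of graphs with such a decomposition. It is closed under subgraphs and under gluing along at most one vertex.

**Lemma 11.** *The 2-connected pieces of a decomposition can be listed as $U_1,U_2,\dots$, with an edge $a_ib_i$ chosen in each, so that the following holds in $T$. If $v\in U_i-a_i$ and $u\in\big(\bigcup_{j<i}U_j\big)-a_i$, then:*

1. *$u$ and $v$ are distinct and non-adjacent;*
2. *if $v\ne b_i$, they have no common neighbour other than $a_i$.*

*Proof.* For each edge of a piece, the bags containing it form a subtree all of whose adhesions are that edge. Rearrange this subtree as a star centred at the piece. Now root the decomposition. If a piece meets its parent in an edge, that edge is a port of a parent frame and is not the adhesion between this frame and its own parent.

List the vertices by processing bags outwards. For a frame with parent adhesion $f$, append its new vertices in a frame ordering starting with $f$. If a child piece is attached along a port $ab$, with $a$ before $b$, insert its other vertices immediately after $b$.

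For a piece attached along at most one vertex, let $a$ be that vertex, or an arbitrary vertex listed first. Append its other vertices and, if the piece is 2-connected, let $b$ be any neighbour of $a$ in it.

For each piece $U$, the set $U-a$ is an interval of the list. Order the pieces by these intervals. A vertex $u\ne a$ preceding this interval lies outside $U$ and its descendant bags. Its only possible neighbour in those bags is $a$: the parent adhesion lies in $\{a,b\}$, and if it contains $b$, then $b$ has no earlier neighbour except $a$. All neighbours of a vertex of $U-\{a,b\}$ lie in those bags. Both assertions follow. $\square$

**Proposition 12 (forcing).** *Let $Y$ be painted, let $S$ be a union of components of $Y_{\rm red}$, and let $R\neq\emptyset$ be the set of red edges outside $S$. There is a painted graph $G$, obtained from disjoint copies of $Y$ by adding vertices and edges, with no new edge meeting a copy of $S$, such that:*

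1. *every good colouring has a copy of $Y$ in which $R$ is monochromatic;*
2. *every small subgraph lies in a tree amalgam of copies of $Y$ and $\Gamma$, where each nonempty adhesion identifies an edge of $R$ with a terminal;*
3. *if all small subgraphs of $Y_{\rm red}-S$ are sparse and belong to $\mathcal T(\mathcal Q)$, the same holds for $G_{\rm red}$ outside the copies of $S$.*

*Proof.* For each pair $e,f\in R$, take a copy of $\Gamma$. Identify every terminal of its first class with $e$ in a new copy of $Y$. Do the same with $f$ for the second class. Homogenise the disjoint union, using the copies of $Y$ as tiles. Lemma 5 and Proposition 10(1) give (1) and (2).

For (3), take a small induced red subgraph $Z$ avoiding the copies of $S$, and restrict an amalgam from (2) to $Z$. By Lemma 9 and Proposition 10(2), $Z$ is sparse and each of its copies of $K$ lies in a copy of $Y$. Replace each restricted $Y$-bag by a $\mathcal Q$-decomposition. The restricted $\Gamma$-bags are frames, attached only along ports or single vertices. This is a $\mathcal Q$-decomposition of $Z$. $\square$

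## 7. Proof of Theorem 1

By Proposition 3, we may assume that both graphs contain cycles. Suppose that they are Ramsey equivalent.

### 7.1 Common invariants

Apply Proposition 12 to an all-red $H$, with $S=\emptyset$. The resulting graph is Ramsey for $H$, and hence for $H'$. So its painting contains a red or blue $H'$.

By Lemma 9, its small red and blue subgraphs are sparse, with all atomic subgraphs $\preceq K$, and the blue ones are low. Interchanging $H$ and $H'$ shows first that they have the same $m$, and then the same $K$. In particular, this copy of $H'$ is red. Proposition 12(3) and symmetry give
$$H\in\mathcal T(\mathcal Q)\iff H'\in\mathcal T(\mathcal Q)\qquad\text{for every }\mathcal Q.\tag{$\dagger$}$$

For $F\subseteq H$, let $\mathcal Q_F$ consist of all $K$-free graphs and all subgraphs of $H$ that are $\preceq F$. Choose the $\prec$-least $L\subseteq H$ with $H\in\mathcal T(\mathcal Q_L)$, and put $\mathcal Q^-=\mathcal Q_L\setminus\{L\}$.

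Since $H$ has no decomposition with only $K$-free pieces, minimality gives $K\subseteq L$. Thus $\mathcal Q^-$ is closed under subgraphs and contains all $K$-free graphs. By minimality and $(\dagger)$,
$$H,H'\in\mathcal T(\mathcal Q_L)\setminus\mathcal T(\mathcal Q^-).$$
Also $L$ is 2-connected, since otherwise each piece isomorphic to $L$ could be replaced by its blocks.

We define a parameter $\rho$, monotone under subgraphs, in two cases.

**Case 1: no vertex of $L$ is adjacent to all the others.** A *layout* of $Z$ is a family of disjoint vertex sets, called *units*, such that:

- every copy of $K$ lies in a unit;
- starting with any prescribed unit, the units can be ordered so that each has at most one vertex with neighbours in earlier units.

Let $\rho(Z)$ be the minimum, over layouts, of the largest size of a unit.

**Case 2: some vertex of $L$ is adjacent to all the others.** A *cluster* of $Z$ is a component of the union of its copies of $L$. Let $\rho(Z)$ be the largest order of a cluster, or zero if there is none.

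In Case 2, $L$ is *triangle-connected*: any two edges are linked by a sequence of triangles in which consecutive triangles share an edge. In a decomposition, each triangle lies in a bag that owns all three of its edges. Hence all edges of a copy of $L$ have one owner, and this owner is a piece because $K\subseteq L$. Applying $(\dagger)$ to the class of $L$-free graphs shows that $H'$ also contains $L$.

We may now interchange $H$ and $H'$, keeping $L$ and $\mathcal Q^-$, so that
$$\rho(H)\le\rho(H')\quad\text{and}\quad H'\not\subseteq H.$$
To do so, take the graph with smaller $\rho$ as $H$, breaking a tie by $\prec$. All constructions below refer to this $H$. We shall build $G\to H$ whose painting contains no red or blue $H'$.

### 7.2 An independent set

Fix a $\mathcal Q_L$-decomposition of $H$. Go through its pieces isomorphic to $L$ in the order of Lemma 11, building a set $I$. If $a_i$ is already in $I$, do nothing. Otherwise add a vertex of $U_i-\{a_i,b_i\}$. In Case 1, choose it non-adjacent to $a_i$.

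By Lemma 11, $I$ is independent, and each new member has at most one neighbour that is adjacent to an earlier member. Thus:

- $H-I\in\mathcal T(\mathcal Q^-)$;
- the edges meeting $I$ form a forest;
- in Case 1, no two members of $I$ have a common neighbour.

Put $d=1$ in Case 1 and $d=|I|$ in Case 2. Fix $j:I\to[d]$ taking different values on any two vertices with a common neighbour.

### 7.3 A blue gadget

We construct a blue graph $B$ with disjoint vertex pairs, called ports, whose union is independent. Vertices outside the ports, and edges between such vertices, are *inner*. We require:

**(P)** If a good colouring of $B$, with its ports added as edges, gives colour 0 to all ports and inner edges, then some inner vertex has edges of colour 1 to $d$ different ports.

**Case 1.** Take an optimal layout of $H$, discard units containing no $K$, and fix a permitted ordering. Call a unit's vertex with earlier neighbours, if there is one, its *entry*.

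In each unit choose a component of the union of its copies of $K$. These copies are its blocks. Root it at the entry if possible, and otherwise arbitrarily. Take a block $Q$ deepest in the block tree, with vertex $p$ nearest the root. Then $Q-p$ avoids the entry and every other copy of $K$. By Lemma 7, choose a loose edge in $Q-p$.

The chosen edges form an induced loose matching $M$. Let $B=H-M$, with ports $M$. Property (P) holds because $H$ is not monochromatic. Moreover, $B$ is a connector, and it has a layout whose units consist of inner vertices and have size less than $\rho(H)$.

**Case 2.** Every copy of $L$ in $H$ is a piece. In each cluster choose the last copy $U_i$ in the order of Lemma 11, and an edge of $U_i-a_i$. By Lemma 11(1), these edges form an induced matching $M$, and each avoids all other copies of $L$. So the clusters of $H-M$ avoid $V(M)$ and have order less than $\rho(H)$.

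These clusters are induced in $H$. To see this, add their copies of $L$ in the order of Lemma 11. Each meets its predecessors in at most one vertex, so components never merge. A new vertex can have an earlier neighbour outside its own copy only if it is $a_i$. In that event the copy starts a new component.

By ownership, each cluster also contains every triangle of $H$ that has an edge in it.

Partition $V(H)\setminus V(M)$ into these clusters and single vertices, obtaining *parts* $C_1,\dots,C_t$. Put $q=d|H|$. Take a copy of $H-M$ for each point of $[q]^t$. Identify the parts $C_i$ of two copies whenever their indices differ only in coordinate $i$. This is $B$; its ports are all the copies of pairs in $M$.

There are at most $|H|q^{t-1}$ inner vertices. In the situation of (P), each of the $q^t$ copies has an edge of colour 1 from one of its ports to an inner vertex. The pigeonhole principle gives (P).

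Every triangle of $B$ lies in one of these copies, since three distinct pairwise intersecting copies have indices on one axis-parallel line. By triangle-connectedness, a copy of $L$ with an edge in a part lies in that part. A copy of $L$ with no such edge would lie in a single $H-M$, which is impossible. Thus every $L$ in $B$ lies in a copy of a part.

### 7.4 Constructing the Ramsey graph

**First construct $X_0$.** For each edge $e$ of $H$, take a copy of $B$ and identify each port with $e$ in a new red copy of $H$. Call these red copies, and all later copies of them, *islands*. Homogenise the disjoint union with the islands as tiles, obtaining $X_0$.

Suppose a good colouring of $X_0$ gives colour 0 to all inner edges. Take a designated copy with identically coloured islands. Some edge $e$ has colour 0 in all of them. By (P), there is an inner vertex $w$ joined in colour 1 to vertices $s_1,\dots,s_d$ in distinct islands.

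**Next construct $X$.** Consider every tuple $(w,s_1,\dots,s_d)$ in $X_0$ in which $w$ is inner and the $s_i$ are neighbours of $w$ in distinct islands. For each tuple, do the following.

- For every $u\in V(H-I)$ take a copy $X_u$ of $X_0$, and write $w_u$ for its copy of $w$.
- For every $v\in I$, identify the islands containing $s_{j(v)}$ in all $X_u$ with $uv\in E(H)$.
- Add a red edge $w_uw_{u'}$ for every $uu'\in E(H-I)$.

Let $P$ be the disjoint union over all tuples. Its tiles are the copies of $X_0$, labelled by $V(X_0)$, and its joints are the islands. This is a tiling because the edges meeting $I$ form a forest. Put $X=P^*$.

No good colouring of $X$ gives colour 0 to all inner edges and colour 1 to all red edges outside the islands. Otherwise take a copy of $P$ with identically coloured tiles. The tuple found above gives a copy of $H$ in colour 1.

**Then construct $Y$.** For each inner edge $e$ of $X$, take a red $H-M_0$ and identify every pair of $M_0$ with $e$ in a new copy of $X$. Homogenise the disjoint union with the copies of $X$ as tiles, obtaining $Y$. If there are no inner edges, take $Y=X$.

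Let $S$ be the union of the islands, which are red components of $Y$. Let $R$ be the set of other red edges. Suppose $R$ is monochromatic in a good colouring, say in colour 1. In a designated copy with identically coloured tiles, every inner edge then has colour 0. This contradicts the property of $X$.

**Finally, obtain $G$ from $Y$ by Proposition 12.** By its first assertion, $G\to H$.

### 7.5 There is no red $H'$

In a tree amalgam of copies of the graph $P$ above, the incidence graph between tiles and the added red copies of $H-I$ is a forest. Different tiles share only island vertices, and each added $H-I$ meets each tile in at most one vertex. Hence a small cycle of $X-S$ that uses a red edge lies in one added $H-I$.

Now consider a small red cycle of $Y-S$ using an edge in a copy of $X$. Replace its excursions from that copy by inner edges. The preceding paragraph shows that there were no excursions, and that the cycle lies in one $H-I$.

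Thus a small 2-connected red subgraph of $Y-S$ either lies in an $H-I$ or uses only edges of the added copies of $H-M_0$. In the latter case it is low, by Lemma 9 with edgeless hosts. Gluing blocks at vertices shows that all small subgraphs of $Y_{\rm red}-S$ are sparse and belong to $\mathcal T(\mathcal Q^-)$.

By Proposition 12(3), there is no red $H'$ outside the islands of $G$. Each island is a red component isomorphic to $H$. Since $H'$ is connected and $H'\not\subseteq H$, there is no red $H'$ at all.

### 7.6 There is no blue $H'$

It suffices to prove $\rho(Z)<\rho(H)$ for every small $Z\subseteq G_{\rm blue}$.

The graph $Y_{\rm blue}$ is a disjoint union of copies of $X_{\rm blue}$ and isolated vertices. The incidence graph between the tiles of $X$ and its islands is a forest in each amalgam from Lemma 5. Applying that lemma to $X_0$ as well shows that the blue edges and islands of $X$ locally lie in a tree amalgam of copies of $B$ and islands, attached along ports.

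**Case 1.** By Lemma 9, $Y_{\rm blue}$ is locally sparse, even after adding the island edges. The same lemma, with edgeless hosts, puts every blue $K$ in a copy of $B$.

We claim that the ends of each edge of $R$ form a closed pair in $Y_{\rm blue}$. We must show that $\delta(Z)\ge2m$ for every small $Z$ containing both ends. This holds whenever no blue path in $Z$ joins them. In particular, it holds for edges of the added copies of $H-M_0$.

Consider an edge $w_uw_{u'}$. Every vertex of $H-I$ has at most one neighbour in $I$. If $u,u'$ have no common neighbour in $I$, their tiles lie in different components of the tile–island incidence graph of $P$. This remains true in the amalgams of Lemma 5, so again there is no blue path in $Z$.

Otherwise $H$ contains a triangle, so $m\ge2$. Locally, a port separates $w_u$ from $w_{u'}$ in the blue graph. If $Z$ contains both vertices of that port, then $\delta(Z)\ge2m$, because adding the port edge preserves sparsity. If $Z$ contains exactly one, then $\delta(Z)\ge2(2m-1)-m\ge2m$. If it contains neither, there is no blue path. This proves the claim.

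Lemma 9 now applies to the blue graph of any amalgam from Proposition 12(2). It shows that every blue $K$ lies in a copy of $B$. Take as units those of the layouts of all copies of $B$. They are disjoint and have size less than $\rho(H)$. It remains to order them, starting with a prescribed unit.

Root the amalgam at the copy of $Y$ containing that unit, and process the copies of $Y$ outwards. Within a copy of $Y$, no blue edge joins units from different copies of $B$. In a later copy of $Y$, only the two ends of its parent adhesion can have neighbours in earlier copies. These are the ends of an edge of $R$, so they do not lie in the same copy of $B$.

Order the units of each $B$ starting with the unit containing such an end, if there is one. In the root copy, begin with the prescribed unit. Every unit then has at most one vertex with earlier neighbours. We have a layout, and so $\rho(Z)<\rho(H)$.

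**Case 2.** The bags in Proposition 12(2) share no blue edges. Neither do the bags in the amalgams of copies of $B$ and islands. By triangle-connectedness, every blue $L$ therefore lies in a copy of $\Gamma$ or of $B$.

The first possibility is excluded because $K\subseteq L$ and $\Gamma_{\rm blue}$ is locally low. In the second, $L$ lies in a copy of a part. These parts are pairwise disjoint and have order less than $\rho(H)$. Again $\rho(Z)<\rho(H)$.

In both cases there is no blue $H'$. Thus $G\to H$ and $G\not\to H'$, contradicting Ramsey equivalence. Theorem 1 follows. $\blacksquare$
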